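# Polynomial-Time Query Learning of Depth-Two Threshold Circuits using Annihilating Filter Cascades

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fourier methods learn a function from membership queries when its spectrum is concentrated on few characters. Halfspaces have no such spectrum, and the known learners for circuits built from them on the Boolean cube take time exponential in the number of gates or in a power of $1/\varepsilon$. This paper replaces the Fourier basis by a cascade of approximate annihilating filters, computed from Hankel operators of the labels. Under any product distribution, the cascade learns depth-two threshold circuits with polynomially bounded top weights in polynomial time. In particular, it learns intersections of $k$ halfspaces in $n$ dimensions in time $\mathrm{poly}(n,k,1/\varepsilon)$. For arbitrary labels, it comes within $\varepsilon$ of the best halfspace in time $\mathrm{poly}(n,1/\varepsilon)$. It comes within $\varepsilon$ of the best function of $k$ halfspaces in time $2^{O(k)}\mathrm{poly}(n,1/\varepsilon)$, and the exponential factor is necessary. Fully polynomial guarantees with arbitrary labels also follow for one-hidden-layer networks and finite automata. All queries are non-adaptive.

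## I. Introduction

Learning with membership queries is the problem of approximating an unknown function from its values at chosen points. Many of its polynomial-time results come from sparse Fourier recovery. The algorithm of Goldreich and Levin [2] and Kushilevitz and Mansour [3] finds the large Fourier coefficients of a function on $\{\pm1\}^n$. Jackson [4] used it to learn DNF formulas and majorities of parities. Gopalan, Kalai and Klivans [5] used it to learn decision trees *agnostically*, that is, to within $\varepsilon$ of the best error in the class when the labels are arbitrary.

Threshold gates have remained outside this theory. Even the majority function needs $n^{\Omega(1/\varepsilon^2)}$ characters for squared error $\varepsilon$, when $\varepsilon$ is fixed and $n$ is large. On the uniform cube, low-degree approximation learns functions of $k$ halfspaces in time $n^{O(k^2/\varepsilon^2)}$ [6] and intersections in time $n^{O(\log k/\varepsilon^2)}$ [7]. With queries, Gopalan, Klivans and Meka [8] obtained time $(nk/\varepsilon)^{O(k)}$ for noiseless labels. Kwek and Pitt [9] learn intersections efficiently, but they need exact answers at real points off the cube. Karchmer [10] treats depth-two circuits on average over certain distributions of targets. To our knowledge, it has been open whether depth-two majority circuits, or even intersections of $k$ halfspaces, can be learned with queries on the uniform cube in polynomial time.

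With arbitrary labels, the question has been open for a single halfspace. Polynomial regression takes time $n^{\mathrm{poly}(1/\varepsilon)}$ [11], and under lattice assumptions random Gaussian examples do not permit a fully polynomial algorithm [12]. Feldman [13] asked whether queries help. Diakonikolas, Kane, Kontonis, Tzamos and Zarifis [14] showed that they do for Gaussian inputs, with time $\mathrm{poly}(n)2^{\mathrm{poly}(1/\varepsilon)}$. Their bounds for networks are also exponential in a power of $1/\varepsilon$. Fully polynomial learners for ReLU networks are known with noiseless queries [15] or with positive output weights [16], [17].

The aim of this paper is to settle both questions. Our use of low-rank Hankel structure has a parallel in the work of Ye, Kim, Jin and Lee [1] on signals with a finite rate of innovation. Such a signal need not be sparse on any fixed grid, but it has annihilating filters and therefore a low-rank Hankel matrix. Its measurements can then be restored without first locating its singularities. A halfspace is a single step in an unknown direction, and we show that it too can be treated by low-rank methods, without ever estimating that direction. Under a product distribution we obtain the following results.

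1. Weighted majorities of arbitrary halfspaces, with top weight $W$, are learnable in time $\mathrm{poly}(n,W,1/\varepsilon)$ (Theorem 5).
2. Halfspaces are agnostically learnable in time $\mathrm{poly}(n,1/\varepsilon)$. Functions of $k$ halfspaces, and threshold circuits of any depth with $k$ gates, cost an extra factor $2^{O(k)}$ (Theorem 6).
3. One-hidden-layer Lipschitz networks (under a moment condition on the inputs) and finite automata are agnostically learnable in fully polynomial time (Theorems 8 and 9).

Several ingredients have precedents. Hankel matrices underlie the exact learning of weighted automata [18]. Successive truncation of their singular spaces is the tensor-train decomposition [19]. It is used in quantum tomography [20], including the agnostic learning of matrix product states [21], which is the closest analogue of our Theorem 1. Related nested projections appear in moment methods [22], [23]. Our paired queries are those of [3], the outer descent follows [5], and the final rounding follows [11]. That agnostic learning of gates yields learning of their majorities is also known [24], as is the low communication cost of threshold gates [25].

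Our treatment differs from these works in three ways. First, the labels need not be close to any low-rank function, and only classical queries are used. Second, the competing function needs only a separate low-rank approximation at each cut of the variables. This gives the factor $2^{O(k)}$ where the branching programs of [8] give $(nk/\varepsilon)^{O(k)}$. Finally, one cascade is enlarged throughout the descent, so its size grows additively.

The method has limitations. The hypothesis is a thresholded matrix product rather than a circuit from the target class. The polynomial exponents are large. Depth-two circuits with many gates and exponentially large top weights are not covered.

Section II gives the general guarantees. Section III applies them to threshold circuits, and Section IV to networks and automata. Section V discusses implementation, and Section VI concludes. The longer proofs are in the Appendix.

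## II. Main Results

### A. Notations

Let $\mu=\mu_1\times\cdots\times\mu_n$ be a product probability measure on $\mathbb R^n$. Its marginals are known and can be sampled; Section III-D removes the first assumption for threshold circuits. For functions, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to real $L^2(\mu)$. We write $\|\cdot\|_{\rm op}$ and $\|\cdot\|_*$ for the operator and nuclear norms.

A query at $x$ returns a label $Y$ whose law depends only on $x$. Given the query points, the answers are independent. A fixed, adversarially corrupted truth table is a special case. For labels in $\{\pm1\}$, put $\mathrm{err}(c)=\Pr[c(x)\ne Y]$ with $x\sim\mu$. We set $\mathrm{sign}(0)=1$.

Throughout, $\varepsilon,\delta\in(0,1)$. Time counts queries, samples, and real arithmetic operations, including comparisons and square roots.

For each coordinate $t$, fix a partition of $\mathbb R$ into at most $q$ intervals, called *cells*. A cell may be a single point. Let $V_t\subset L^2(\mu_t)$ be the space of functions constant on cells. The normalized indicators of the cells of positive mass form an orthonormal basis of $V_t$, which we list in a vector $\mathbf e_t(x_t)$. Let $Q_t$ be the orthogonal projection of $L^2(\mu)$ that averages $x_t$ over its cell.

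For $1\le t\le n$, write $x=(u,v)$, with prefix $u=(x_1,\dots,x_t)$ and suffix $v$. The *Hankel operator* of $g$ at cut $t$ is
$$
\mathscr H_t(g):L^2(\mu_{>t})\to L^2(\mu_{\le t}),\qquad (\mathscr H_t(g)\varphi)(u)=\mathbb E_v[g(u,v)\varphi(v)].
$$
For $t=n$ its domain is $\mathbb R$. Its kernel depends only on the sum $(u,0)+(0,v)$ of the row and column indices. In particular, a sum of $r$ exponentials has rank at most $r$ at every cut, whatever its frequencies. We use two standard facts:
$$
|\langle f,g\rangle|\le\|\mathscr H_t(f)\|_{\rm op}\|\mathscr H_t(g)\|_*,\qquad
\|g\|\le\|\mathscr H_t(g)\|_*\le\sqrt{\operatorname{rank}\mathscr H_t(g)}\,\|g\|. \tag{1}
$$

Call $g$ **$(\Lambda,\rho)$-compressible** if for every $t$ there is a function $g_t$ with
$$
Q_tg_t=g_t,\qquad \|\mathscr H_t(g_t)\|_*\le\Lambda,\qquad \|g-g_t\|\le\rho. \tag{2}
$$
The approximants at different cuts may be unrelated. If each $g_i$ is $(\Lambda,\rho)$-compressible and $\sum_i|a_i|\le W$, then $\sum_i a_ig_i$ is $(W\Lambda,W\rho)$-compressible.

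The first condition in (2) can be imposed afterwards. Indeed, $Q_t$ multiplies $\mathscr H_t$ on the left by an orthogonal projection, so for any $\tilde g$,
$$
\|\mathscr H_t(Q_t\tilde g)\|_*\le\|\mathscr H_t(\tilde g)\|_*,\qquad
\|g-Q_t\tilde g\|\le\|g-Q_tg\|+\|g-\tilde g\|. \tag{3}
$$

### B. Annihilating Filter Cascade

A *cascade* is a sequence of spaces
$$
E_0=\mathbb R,\qquad E_t\subseteq E_{t-1}\otimes V_t\subseteq L^2(\mu_{\le t}).
$$
Its *width* is $\max_{0\le t\le n}\dim E_t$. It is stored as matrices $U_t$ with orthonormal columns. These generate orthonormal bases $\Psi_t$ of $E_{t-1}\otimes V_t$ and $\Phi_t$ of $E_t$:
$$
\Phi_0=1,\qquad \Psi_t=\Phi_{t-1}\otimes\mathbf e_t(x_t),\qquad \Phi_t=U_t^T\Psi_t. \tag{4}
$$
Thus a function in $E_n$ can be evaluated by $n$ matrix–vector products and one inner product. The *empty* cascade has $E_t=\{0\}$ for $t\ge1$.

Suppose that $|Y|\le1$, and let $f(x)=\mathbb E[Y\mid x]$. A function $\varphi$ of the prefix is a *$\tau$-annihilating filter* for $f$ if
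$$
\|\mathscr H_t(f)^*\varphi\|\le\tau\|\varphi\|.
$$
For $\varphi=\mathbf z^T\Psi_t$, the square of the left side is $\mathbf z^TG_t\mathbf z$, where
$$
G_t=\mathbb E\left[f(u,v)f(u',v)\,\Psi_t(u)\Psi_t(u')^T\right] \tag{5}
$$
and $u,u',v$ are independent. This small matrix can be estimated by querying pairs of points with a common suffix.

A *sweep* enlarges a given cascade until every direction it discards is a $\tau$-annihilating filter. For $t=1,\dots,n$ it performs the following steps.

1. Form $\Psi_t$ from the already enlarged $\Phi_{t-1}$. Pad the old $U_t$ with zero rows, so that it represents the same functions as before.
2. From fresh queries, compute a symmetric $\hat G_t$ with $\|\hat G_t-G_t\|_{\rm op}\le\tau^2/4$.
3. Diagonalize the compression of $\hat G_t$ to the orthogonal complement of the columns of $U_t$. Append to $U_t$ the orthonormal eigenvectors whose eigenvalues exceed $\tau^2/2$.

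The sweep then computes an estimate $\hat{\mathbf c}$ of $\mathbb E[Y\Phi_n(x)]$ and returns $h=\hat{\mathbf c}^T\Phi_n$.

**Theorem 1.** *Let $|Y|\le1$ and $0<\tau\le1$. Start from a cascade of width $D_0$, and put $D=D_0+4/\tau^2$. A sweep uses $O(nq^2D^2\tau^{-4}\log(nqD/\delta))$ queries and time polynomial in this number. With probability at least $1-\delta$, it returns a cascade of width at most $D$ that contains the old one at every level, and a function $h\in E_n$, with the following properties. If $P$ is the orthogonal projection onto $E_n$, then $\|h-Pf\|\le\tau$ and*
$$
|\langle f-Pf,g\rangle|\le n\tau\Lambda+\sqrt n\,\rho \tag{6}
$$
*simultaneously for all $\Lambda,\rho$ and all $(\Lambda,\rho)$-compressible $g$.*

*Proof.* See Appendix A. ∎

Theorem 1 assumes nothing about the structure of $f$. The discarded part $f-Pf$ may be large, but it is nearly orthogonal to every compressible function.

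### C. Performance Guarantees for Loss Minimization

Let $\ell(y,z)$ be convex and $1$-Lipschitz in $z$, with a subgradient $\ell'(y,z)$ that we can evaluate. Put $L(g)=\mathbb E\,\ell(Y,g(x))$, and assume $\mathbb E|\ell(Y,0)|<\infty$.

**Theorem 2.** *Given $\Lambda\ge1$, one can compute in time $\mathrm{poly}(n,q,\Lambda,1/\varepsilon,\log(1/\delta))$ a cascade and a function $F\in E_n$ such that, with probability at least $1-\delta$,*
$$
L(F)\le L(g)+\varepsilon+\sqrt n\,\rho
$$
*for all $\rho\le1$ and all $(\Lambda,\rho)$-compressible $g$.*

*Proof.* See Appendix B. ∎

Next, let $\mathcal G$ be a family of $\{\pm1\}$-valued functions, and let $W\ge1$. Define $\mathrm{MAJ}_W(\mathcal G)$ as the set of functions $\mathrm{sign}(g)$ with
$$
g=\sum_i a_ig_i,\qquad g_i\in\mathcal G,\qquad \sum_i|a_i|\le W,\qquad |g|\ge1\ \ \mu\text{-almost everywhere}. \tag{7}
$$
Note that $\mathcal G\subseteq\mathrm{MAJ}_1(\mathcal G)$.

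**Theorem 3.** *Let $Y\in\{\pm1\}$. Suppose that every member of $\mathcal G$ is $(\Lambda,\rho)$-compressible, with $\Lambda\ge1$ and $\rho\le\varepsilon/(2W\sqrt n)$. In time $\mathrm{poly}(n,q,\Lambda,W,1/\varepsilon,\log(1/\delta))$ one can compute a classifier $\hat c$ such that, with probability at least $1-\delta$,*
$$
\mathrm{err}(\hat c)\le\frac{W+1}{2}\inf_{c\in\mathrm{MAJ}_W(\mathcal G)}\mathrm{err}(c)+\varepsilon. \tag{8}
$$

*Proof.* Use the hinge loss $\ell(y,z)=\max(0,1-yz)$. Let $c=\mathrm{sign}(g)$ with $g$ as in (7). The loss of $g$ is zero when $Y=c(x)$, and at most $W+1$ otherwise. Since $g$ is $(W\Lambda,W\rho)$-compressible, Theorem 2 gives, with probability at least $1-\delta/2$, one function $F$ with
$$
L(F)\le(W+1)\,\mathrm{err}(c)+3\varepsilon/2
$$
for all such $c$.

For $\theta$ uniform on $[-1,1]$ and any $y\in\{\pm1\}$ and $z\in\mathbb R$, we have $\Pr_\theta[\mathrm{sign}(z-\theta)\ne y]\le\ell(y,z)/2$. Hence some classifier $\mathrm{sign}(F-\theta)$ has error at most $L(F)/2$. These classifiers form a class of VC dimension at most one. Empirical minimization on $O(\varepsilon^{-2}\log(4/\delta))$ fresh examples therefore finds one within $\varepsilon/4$ of the best, with probability at least $1-\delta/2$. This proves (8). ∎

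## III. Guaranteed Learning of Threshold Circuits

By Theorem 3, it remains to show that threshold gates are compressible.

### A. Threshold Trees

A *threshold tree* is a binary decision tree with leaves labelled $\pm1$ whose internal nodes test inequalities $\mathbf w\cdot x\ge\theta$. The coefficients are arbitrary real numbers. Let $\mathcal T_k$ be the set of functions computed by such trees of depth at most $k$, where $k\ge1$.

The class $\mathcal T_1$ consists of the halfspaces and the constants. The class $\mathcal T_k$ contains every Boolean function of $k$ halfspaces. It also contains every threshold circuit with $k$ gates, because a gate becomes a halfspace in $x$ once the values of the earlier gates are fixed.

**Lemma 4.** *Let $0<\rho<1$. Suppose that every cell is a single point or has mass at most $2^{-k}\rho^2$. Then every $g\in\mathcal T_k$ is $(\Lambda,2\rho)$-compressible, with*
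$$
\Lambda=39^k\left(1+\frac{\ln(1/\rho)}{k}\right)^k\le\frac{39^k}{\rho}.
$$

*Proof.* See Appendix C. ∎

Such cells exist for every marginal. Put $N=\lceil2^k/\rho^2\rceil$. Take the quantiles of orders $1/N,\dots,(N-1)/N$ as single-point cells, together with the open intervals they leave. Each of these intervals has mass at most $1/N$, and $q\le2N$. On the Boolean cube, only two cells have positive mass.

### B. Depth-Two Circuits and Intersections of Halfspaces

**Theorem 5.** *Let $\mu$ be any product distribution, and let the labels in $\{\pm1\}$ be arbitrary. In time $\mathrm{poly}(n,W,1/\varepsilon,\log(1/\delta))$ one can compute $\hat c$ such that, with probability at least $1-\delta$,*
$$
\mathrm{err}(\hat c)\le\frac{W+1}{2}\inf_{c\in\mathrm{MAJ}_W(\mathcal T_1)}\mathrm{err}(c)+\varepsilon.
$$
*In particular, the error is at most $\varepsilon$ if the labels are given by a member of $\mathrm{MAJ}_W(\mathcal T_1)$.*

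*Proof.* Apply Lemma 4 with $k=1$ and $\rho=\varepsilon/(4W\sqrt n)$, and then Theorem 3. Here $q=O(\rho^{-2})$ and $\Lambda=O(\log(1/\rho))$. ∎

Consider a depth-two threshold circuit with bottom gates $g_i$ and top gate $\sum_i m_ig_i\ge\theta$. Suppose the $m_i$ are integers with $\sum_i|m_i|=m$. We may take $\theta$ to be an integer with $|\theta|\le m+1$. Then $2(\sum_i m_ig_i-\theta)+1$ satisfies (7) with $W=4m+3$. Hence these circuits are learnable in time $\mathrm{poly}(n,m,1/\varepsilon)$, with no restriction on the bottom weights. This includes all polynomial-size depth-two majority circuits.

An intersection of $k$ halfspaces is the sign of $\sum_{i=1}^kg_i-(k-1)$, so it has $W=2k-1$. It is learned in time $\mathrm{poly}(n,k,1/\varepsilon)$. If the labels are corrupted on a set of measure $\nu$, the error is at most $k\nu+\varepsilon$.

### C. Agnostic Learning of Halfspaces and Their Functions

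**Theorem 6.** *Let $\mu$ be any product distribution, and let the labels in $\{\pm1\}$ be arbitrary. In time $2^{O(k)}\mathrm{poly}(n,1/\varepsilon,\log(1/\delta))$ one can compute $\hat c$ such that, with probability at least $1-\delta$,*
$$
\mathrm{err}(\hat c)\le\inf_{c\in\mathcal T_k}\mathrm{err}(c)+\varepsilon.
$$

*Proof.* Apply Lemma 4 with $\rho=\varepsilon/(4\sqrt n)$, and then Theorem 3 with $W=1$. Both $q$ and $\Lambda$ are at most $2^{O(k)}\mathrm{poly}(n,1/\varepsilon)$. ∎

For $k=1$ and Gaussian inputs, this replaces the factor $2^{\mathrm{poly}(1/\varepsilon)}$ of [14] by a polynomial. The time remains polynomial for $k=O(\log n)$.

The factor $2^{O(k)}$ cannot be reduced to $2^{o(k)}$. On the uniform cube with $n=k$, every Boolean function belongs to $\mathcal T_k$. A learner that sees at most $2^{k-1}$ values of a uniformly random function has expected error at least $1/4$. It therefore fails the guarantee for $\varepsilon=\delta=1/10$.

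### D. Unknown Marginals

The algorithm uses the marginals only through the cells, their masses, and a sampler. Samples from $\mu$ can supply all three.

**Lemma 7.** *Theorems 5 and 6 hold, with their time bounds in expectation, when the product distribution $\mu$ is available only through independent samples.*

*Proof.* See Appendix D. ∎

## IV. Guaranteed Learning of Networks and Automata

### A. One-Hidden-Layer Networks

For $B\ge1$, let $\mathcal N_B$ consist of the finite sums
$$
g(x)=a_0+\sum_{i\ge1}a_i\sigma_i(\mathbf w_i\cdot x),\qquad \sum_{i\ge0}|a_i|\le B,\qquad \|\mathbf w_i\|_2\le1,
$$
where each $\sigma_i$ is $1$-Lipschitz and $\sigma_i(0)=0$. The activations are unknown and may differ, so biases can be absorbed into them and into $a_0$. The number of units and the signs of the $a_i$ are unrestricted.

**Theorem 8.** *Suppose that $\mathbb Ex_t=0$ and $\mathbb Ex_t^4\le3$ for all $t$, as holds for the standard Gaussian and the uniform cube. Let the labels be arbitrary, subject to $\mathbb EY^4\le B^4$. In time $\mathrm{poly}(n,B,1/\varepsilon,\log(1/\delta))$ one can compute $F$ such that, with probability at least $1-\delta$,*
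$$
\sqrt{\mathbb E(Y-F(x))^2}\le\inf_{g\in\mathcal N_B}\sqrt{\mathbb E(Y-g(x))^2}+\varepsilon.
$$

*Proof.* See Appendix E. ∎

### B. Branching Programs

Suppose that each $\mu_t$ is supported on at most $q$ points, and place them in separate cells, so that $Q_t$ is the identity. Let $\mathcal B_r$ be the set of $\{\pm1\}$-valued functions computed by branching programs that read $x_1,\dots,x_n$ once, in this order, with at most $r$ states per layer. This includes deterministic automata with $r$ states.

**Theorem 9.** *The guarantee (8) holds for $\mathcal G=\mathcal B_r$ in time $\mathrm{poly}(n,q,r,W,1/\varepsilon,\log(1/\delta))$.*

*Proof.* For $g\in\mathcal B_r$, the function $g(u,\cdot)$ is determined by the state reached after reading $u$. Thus $\mathscr H_t(g)$ has rank at most $r$, and $g$ is $(\sqrt r,0)$-compressible by (1). Apply Theorem 3. ∎

With $W=1$, this learns automata under adversarial label errors. Ron and Rubinfeld [26] treated random persistent errors. For general $W$ on the cube, the theorem covers majorities of symmetric gates, since a symmetric function of any subset of the variables has $r\le n+1$. The majorities of parities learned in [4] have $r=2$.

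## V. Algorithm Implementation

All queries can be drawn before any label is seen. Their number is fixed by the width bound of Theorem 1, and a sweep is aborted if it would exceed that bound. Each query point has law $\mu$, and the only dependence is the shared suffix within a pair. In particular, the learner never leaves the support of $\mu$.

Exact eigenvectors are unnecessary. First estimate $G_t$ to accuracy $\tau^2/8$. Jacobi's method then finds, in polynomially many operations, an orthonormal basis in which the compressed matrix has an off-diagonal part of norm at most $\tau^2/8$. Deleting that part gives another valid choice of $\hat G_t$, for which Step 3 is exact.

A cascade of width $D$ occupies $O(nqD^2)$ real numbers. By (4), the hypothesis can be evaluated in the same order of operations, with no further queries.

## VI. Conclusion

Low-rank approximation of Hankel matrices lets one process a signal without identifying its parameters. Applied to one coordinate at a time, it gives polynomial-time query learners for depth-two threshold circuits with polynomially bounded top weights, and for halfspaces under arbitrary labels, over every product distribution. It remains to reduce the exponents and to treat unrestricted top weights.

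## Appendix

### A. Proof of Theorem 1

*Estimation.* Condition on the earlier levels. Let $\psi_1,\dots,\psi_m$ be the entries of $\Psi_t$. They are orthonormal, and $m\le qD$. Query $(u,v)$ and $(u',v)$, obtaining $Y$ and $Y'$. The variable $YY'\psi_i(u)\psi_j(u')$ has mean $(G_t)_{ij}$. Since $u$ and $u'$ are independent, its second moment is at most $\mathbb E\psi_i^2\,\mathbb E\psi_j^2=1$.

By the median-of-means estimator, $O(m^2\tau^{-4}\log(nqD/\delta))$ pairs give all entries to accuracy $\tau^2/(8m)$, except with probability $\delta/(n+1)$. After symmetrization, the operator norm error is at most $\tau^2/8$. Each entry of $Y\Phi_n(x)$ also has second moment at most one. The same estimator therefore gives $\hat{\mathbf c}$ to Euclidean accuracy $\tau$ within the stated query bound, and this means $\|h-Pf\|\le\tau$. From now on, assume that all $n+1$ estimates succeed.

*Width.* The matrix $G_t$ is positive semidefinite. By Bessel's inequality,
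$$
\operatorname{tr}G_t=\mathbb E_v\sum_i\big(\mathbb E_u[f(u,v)\psi_i(u)]\big)^2\le\|f\|^2\le1.
$$
The appended vectors are orthonormal, and each satisfies $\mathbf z^TG_t\mathbf z>\tau^2/4$. Hence there are at most $4/\tau^2$ of them.

*Annihilation.* Let $N_t$ be the orthogonal complement of the new $E_t$ in $E_{t-1}\otimes V_t$. A unit element $\mathbf z^T\Psi_t$ of $N_t$ has $\mathbf z^T\hat G_t\mathbf z\le\tau^2/2$, and so $\mathbf z^TG_t\mathbf z\le\tau^2$. Thus $N_t$ consists of $\tau$-annihilating filters. If $\Pi_t$ is the orthogonal projection onto $N_t$, then
$$
\|\Pi_t\mathscr H_t(f)\|_{\rm op}\le\tau. \tag{9}
$$

*Telescoping.* Let $P_t$ be the orthogonal projection of $L^2(\mu)$ onto $E_t\otimes L^2(\mu_{>t})$. These spaces decrease with $t$, and $P_0=I$, $P_n=P$. Therefore the functions $d_t=(P_{t-1}-P_t)f$ are mutually orthogonal, and
$$
f-Pf=\sum_{t=1}^nd_t,\qquad \sum_{t=1}^n\|d_t\|\le\sqrt n. \tag{10}
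$$
The operator $Q_tP_{t-1}$ is the projection onto $E_{t-1}\otimes V_t\otimes L^2(\mu_{>t})$, and $Q_tP_t=P_t$. It follows that $\mathscr H_t(Q_td_t)=\Pi_t\mathscr H_t(f)$.

Let $g_t$ be as in (2). By (1) and (9),
$$
|\langle d_t,g\rangle|\le|\langle Q_td_t,g_t\rangle|+\|d_t\|\,\|g-g_t\|\le\tau\Lambda+\rho\|d_t\|.
$$
Summing over $t$ and using (10) proves (6). ∎

### B. Proof of Theorem 2

Set
$$
\eta=\frac\varepsilon8,\qquad S=\left\lceil\frac{64\Lambda^2}{\varepsilon^2}\right\rceil,\qquad \tau=\frac{\varepsilon}{2\,(2\eta S+(n+2)\Lambda)}.
$$
Start with $F_0=0$ and the empty cascade. For $s=0,\dots,S-1$, sweep the current cascade with the labels $\ell'(Y,F_s(x))\in[-1,1]$ and failure probability $\delta/S$. Each such label costs one query. Let $h_s$ be the output, and put $F_{s+1}=F_s-\eta h_s$. Return $F=S^{-1}\sum_{s<S}F_s$. The width never exceeds $1+4S/\tau^2$, so the time is polynomial.

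Assume that all sweeps succeed. Let $f_s(x)=\mathbb E[\ell'(Y,F_s(x))\mid x]$, and let $P^{(s)}$ be the projection produced by sweep $s$. Cascades only grow, so $F_s$ lies in the range of $P^{(s)}$. Hence
$$
\langle f_s-P^{(s)}f_s,F_s\rangle=0. \tag{11}
$$
Also $\|h_s\|\le1+\tau\le2$, and thus $\|F_s\|\le2\eta S$.

Let $g$ be $(\Lambda,\rho)$-compressible with $\rho\le1$. By (1) and (2), $\|g\|\le\Lambda+\rho\le2\Lambda$. Convexity, (11) and Theorem 1 give
$$
\begin{aligned}
L(F_s)-L(g)&\le\langle f_s,F_s-g\rangle\\
&=\langle P^{(s)}f_s,F_s-g\rangle-\langle f_s-P^{(s)}f_s,g\rangle\\
&\le\langle h_s,F_s-g\rangle+\tau(2\eta S+2\Lambda)+n\tau\Lambda+\sqrt n\,\rho\\
&=\langle h_s,F_s-g\rangle+\varepsilon/2+\sqrt n\,\rho.
\end{aligned} \tag{12}
$$
Next, sum the identity
$$
2\eta\langle h_s,F_s-g\rangle=\|F_s-g\|^2-\|F_{s+1}-g\|^2+\eta^2\|h_s\|^2
$$
over $s$. This yields
$$
\frac1S\sum_{s<S}\langle h_s,F_s-g\rangle\le\frac{4\Lambda^2}{2\eta S}+2\eta\le\frac\varepsilon2.
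$$
Averaging (12) and using the convexity of $L$ completes the proof. ∎

### C. Proof of Lemma 4

Pad the tree with trivial tests so that all leaves have depth $k$, and fix a cut $t$. A *rectangle* is a product of a measurable set of prefixes and a measurable set of suffixes. Conditioned on a rectangle of positive measure, $u$ and $v$ remain independent.

We maintain a partition into rectangles, up to null sets. Each rectangle is assigned a node of the tree that all its points reach, and its *depth* is the depth of that node. Initially the whole space is assigned to the root. A rectangle assigned to a leaf is *finished*.

*One round.* Each unfinished rectangle is split as follows. Write the test at its node as $A(u)\ge C(v)$, and let $m$ be a conditional median of $A$. The test is decided on each of the three subrectangles
$$
\{A\ge m,\ C\le m\},\qquad\{A<m,\ C\ge m\},\qquad\{A=m,\ C>m\}.
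$$
Assign each of them to the appropriate child. The remaining two,
$$
\{A<m,\ C<m\},\qquad\{A>m,\ C>m\},
$$
stay at the current node. Null rectangles are dropped.

Let $\alpha_-,\alpha_+\le1/2$ be the conditional probabilities of $A<m$ and $A>m$. Define $\beta_-,\beta_+$ in the same way for $C$, so that $\beta_-+\beta_+\le1$. The two undecided pieces satisfy
$$
\alpha_-\beta_-+\alpha_+\beta_+\le\tfrac12,\qquad \sqrt{\alpha_-\beta_-}+\sqrt{\alpha_+\beta_+}\le1, \tag{13}
$$
where the second bound is Cauchy–Schwarz. The square roots of the conditional masses of the three decided pieces sum to at most $\sqrt3<2$.

Put $\lambda=\ln(1/\rho)$ and perform $J=\lceil3k+7\lambda\rceil$ rounds. Let $\tilde g$ equal $g$ on the finished rectangles and zero elsewhere.

*Approximation error.* Consider the sum of $\mu(R)2^{-\mathrm{depth}(R)}$ over the unfinished rectangles $R$. It starts at one. By the first bound in (13), each round multiplies it by at most $3/4$. Therefore
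$$
\|g-\tilde g\|^2\le2^k(3/4)^J\le(27/32)^k(3/4)^{7\lambda}\le\rho^2,
$$
since $7\ln(4/3)>2$.

*Nuclear norm.* Let $s_{j,i}$ be the sum of $\sqrt{\mu(R)}$ over the rectangles of depth $i$ after $j$ rounds, with $s_{j,-1}=0$. The two bounds on square roots give
$$
s_{j,i}\le s_{j-1,i}+2s_{j-1,i-1}.
$$
This also holds for $i=k$, because finished rectangles are left unchanged. By induction, $s_{j,i}\le2^i\binom ji$.

The operator $\mathscr H_t(\mathbf 1_R)$ has rank one and nuclear norm $\sqrt{\mu(R)}$, and $g$ is constant on each finished rectangle. Since $J\le4k+7\lambda$,
$$
\|\mathscr H_t(\tilde g)\|_*\le2^k\binom Jk\le\left(\frac{2eJ}{k}\right)^k\le39^k\left(1+\frac\lambda k\right)^k\le39^ke^\lambda.
$$

*Averaging over cells.* Fix all coordinates except $x_t$. The tree has fewer than $2^k$ tests. Each is monotone in $x_t$, so it is nonconstant on at most one cell, and that cell is not a single point. The cells on which $g$ is nonconstant therefore have total mass at most $\rho^2$. On each of them the conditional variance of $g$ is at most one. Hence $\|g-Q_tg\|\le\rho$.

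By (3), the function $g_t=Q_t\tilde g$ satisfies (2) with parameters $(\Lambda,2\rho)$. ∎

### D. Proof of Lemma 7

For Theorem 6, take $W=1$ below. Let $\kappa_0$ be the bound on cell masses required for accuracy $\varepsilon/2$, and put
$$
\kappa=\min\{\kappa_0/4,\ \varepsilon/(12nW)\}.
$$

For each coordinate, draw $O(\kappa^{-2}\log(2n/\delta))$ samples. Use the sampled values and the open intervals they leave as cells, and let $q$ bound their number. By the Dvoretzky–Kiefer–Wolfowitz inequality, every empirical distribution function is uniformly within $\kappa/2$ of the true one, so each open cell has mass at most $\kappa$. With fresh samples, estimate every cell mass to within $\kappa/q$. Polynomially many samples make all these statements hold with probability at least $1-\delta/2$.

Replace the estimates below $2\kappa/q$ by zero. The resulting vector is within $3\kappa$ of the true mass vector in $\ell_1$. Its normalization $\hat p$ is therefore within $6\kappa$. Define
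$$
\hat\mu_t=\sum_I\hat p_I\,\mu_t(\,\cdot\mid I),
$$
where $I$ ranges over the retained cells. This measure is within $3\kappa$ of $\mu_t$ in total variation. Its cell masses are known exactly, and its open cells have mass at most $4\kappa\le\kappa_0$. Each retained cell has true mass at least $\kappa/q$, so rejection sampling draws from $\hat\mu_t$ in at most $q/\kappa$ expected trials.

Run the learner under $\hat\mu=\prod_t\hat\mu_t$ with parameters $\varepsilon/2$ and $\delta/2$. The margin condition in (7) persists because $\hat\mu\ll\mu$. Passing between $\mu$ and $\hat\mu$ changes any error probability by at most $3n\kappa$. The additional error is thus at most $3n\kappa\,(1+(W+1)/2)\le6Wn\kappa\le\varepsilon/2$. ∎

### E. Proof of Theorem 8

*Compressibility.* Let $0<\rho<1$. Define $[z]$ by clipping $z$ to the interval from $-3/\rho$ to $3/\rho$ and then rounding toward zero to a multiple of $\rho$. This map takes at most $7/\rho^2$ values. If $\mathbb EZ^4\le9$, clipping and rounding each cost at most $\rho$ in $L^2$, so $\|Z-[Z]\|\le2\rho$. Use the level sets of this map as cells.

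Consider one unit $\phi(x)=\sigma(\mathbf w\cdot x)$, and split $\mathbf w\cdot x=A(u)+C(v)$ at cut $t$. Independence and the moment assumptions give $\mathbb EA^4\le9$ and $\mathbb EA^2,\mathbb EC^2\le\sqrt3$. Put $\tilde\phi=\sigma([A]+C)$. Then
$$
\|\phi-\tilde\phi\|\le2\rho,\qquad \|\tilde\phi\|\le2\cdot3^{1/4}<\sqrt7,\qquad \operatorname{rank}\mathscr H_t(\tilde\phi)\le7/\rho^2.
$$
By (1), $\|\mathscr H_t(\tilde\phi)\|_*\le7/\rho$.

Replacing $x_t$ by $[x_t]$ changes $\phi$ by at most $2\rho$ in norm and gives a function in the range of $Q_t$. Hence $\|\phi-Q_t\phi\|\le2\rho$. By (3), each unit is $(7/\rho,4\rho)$-compressible, and so is the constant $1$. Every $g\in\mathcal N_B$ is therefore $(7B/\rho,4B\rho)$-compressible.

*Regression.* Let $M=8B^2/\varepsilon$, and let $\bar Y$ be $Y$ clipped to $[-M,M]$. With norms taken over $(x,Y)$, we have $\|Y-\bar Y\|\le B^2/M=\varepsilon/8$. Apply Theorem 1 to the labels $\bar Y/M$, starting from the empty cascade, and return $F=Mh$.

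Here $Mf=\mathbb E[\bar Y\mid x]$. Since $f-Pf$ is orthogonal to $Pf$, every $g\in\mathcal N_B$ satisfies
$$
\begin{aligned}
\|\bar Y-MPf\|^2-\|\bar Y-g\|^2&=2M\langle f-Pf,g\rangle-\|MPf-g\|^2\\
&\le2M\left(7n\tau B/\rho+4\sqrt n\,B\rho\right).
\end{aligned}
$$
Choose $\rho=\varepsilon^2/(64MB\sqrt n)$ and $\tau=\varepsilon^2\rho/(112MBn)$. Then the right side equals $\varepsilon^2/4$, and $M\tau\le\varepsilon/4$. The triangle inequality now gives
$$
\|Y-F\|\le\frac\varepsilon8+\frac\varepsilon4+\|\bar Y-g\|+\frac\varepsilon2\le\|Y-g\|+\varepsilon.
$$
Both $q$ and $1/\tau$ are polynomial in $n$, $B$ and $1/\varepsilon$. ∎

## References

[1] J. C. Ye, J. M. Kim, K. H. Jin, and K. Lee, "Compressive sampling using annihilating filter-based low-rank interpolation," arXiv:1511.08975, 2015.

[2] O. Goldreich and L. Levin, "A hard-core predicate for all one-way functions," *STOC*, 1989.

[3] E. Kushilevitz and Y. Mansour, "Learning decision trees using the Fourier spectrum," *SIAM J. Comput.*, 1993.

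[4] J. Jackson, "An efficient membership-query algorithm for learning DNF with respect to the uniform distribution," *J. Comput. Syst. Sci.*, 1997.

[5] P. Gopalan, A. Kalai, and A. Klivans, "Agnostically learning decision trees," *STOC*, 2008.

[6] A. Klivans, R. O'Donnell, and R. Servedio, "Learning intersections and thresholds of halfspaces," *J. Comput. Syst. Sci.*, 2004.

[7] D. Kane, "The average sensitivity of an intersection of half spaces," *STOC*, 2014.

[8] P. Gopalan, A. Klivans, and R. Meka, "Learning functions of halfspaces using prefix covers," *COLT*, 2012.

[9] S. Kwek and L. Pitt, "PAC learning intersections of halfspaces with membership queries," *Algorithmica*, 1998.

[10] A. Karchmer, "Distributional PAC-learning from Nisan's natural proofs," *ITCS*, 2024.

[11] A. Kalai, A. Klivans, Y. Mansour, and R. Servedio, "Agnostically learning halfspaces," *SIAM J. Comput.*, 2008.

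[12] I. Diakonikolas, D. Kane, and L. Ren, "Near-optimal cryptographic hardness of agnostically learning halfspaces and ReLU regression under Gaussian marginals," *ICML*, 2023.

[13] V. Feldman, "On the power of membership queries in agnostic learning," *J. Mach. Learn. Res.*, 2009.

[14] I. Diakonikolas, D. Kane, V. Kontonis, C. Tzamos, and N. Zarifis, "Agnostically learning multi-index models with queries," *FOCS*, 2024.

[15] S. Chen, A. Klivans, and R. Meka, "Efficiently learning one hidden layer ReLU networks from queries," *NeurIPS*, 2021.

[16] I. Diakonikolas, J. Diakonikolas, P. Wang, and N. Zarifis, "Learning positive linear combinations of ReLUs in fully polynomial time," arXiv:2610.32940, 2026.

[17] Z. Zheng, "Polynomial learning of positive ReLU networks under Gaussian inputs," arXiv:2610.25116, 2026.

[18] A. Beimel, F. Bergadano, N. Bshouty, E. Kushilevitz, and S. Varricchio, "Learning functions represented as multiplicity automata," *J. ACM*, 2000.

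[19] I. Oseledets, "Tensor-train decomposition," *SIAM J. Sci. Comput.*, 2011.

[20] M. Cramer et al., "Efficient quantum state tomography," *Nature Commun.*, 2010.

[21] A. Bakshi, J. Bostanci, W. Kretschmer, Z. Landau, J. Li, A. Liu, R. O'Donnell, and E. Tang, "Learning the closest product state," *STOC*, 2025.

[22] J. Li and A. Liu, "Clustering mixtures with almost optimal separation in polynomial time," *STOC*, 2022.

[23] I. Diakonikolas and D. Kane, "Implicit high-order moment tensor estimation and learning latent variable models," arXiv:2411.15669, 2024.

[24] V. Feldman, "Distribution-specific agnostic boosting," *ICS*, 2010.

[25] N. Nisan, "The communication complexity of threshold gates," in *Combinatorics, Paul Erdős is Eighty*, 1993.

[26] D. Ron and R. Rubinfeld, "Learning fallible deterministic finite automata," *Mach. Learn.*, 1995.
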